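\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\oD}{\overline{\mathcal{D}}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\Zo}{Z^{\circ}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\supp}{\operatorname{supp}}

\title{Asymptotics of Kac--Moody root multiplicities via analytic combinatorics in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the multiplicities of the imaginary roots of an indecomposable symmetrizable Kac--Moody algebra of indefinite type with $r$ simple roots. In 1984, Kac and Peterson showed that $\mult(n\beta)$ has an exponential growth rate $\psi(\beta)$. They conjectured that $\mult(n\beta)\sim C(\beta)\,n^{-(r+1)/2}e^{n\psi(\beta)}$ for every root $\beta$ in the interior of the imaginary cone. We prove this conjecture, with a formula for the constant and a complete asymptotic expansion which is locally uniform in the direction of $\beta$. The proof uses the signed orbit sum in the denominator identity to express the multiplicities through diagonals of a meromorphic function, and shows that each diagonal is governed by a single smooth, nondegenerate, minimal critical point. We also obtain asymptotics for roots on the boundary of the cone, and for weight multiplicities of integrable highest weight modules.
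\end{abstract}

\maketitle

%-------------------------------------------------
\section{Introduction}
\label{sec:intro}
%-------------------------------------------------

The root multiplicities of Kac--Moody algebras of finite and affine type are completely known. In indefinite type their determination is a long-standing problem, surveyed in~\cite{CFL14}. Any single multiplicity can be computed from the alternating formula of Berman and Moody~\cite{BM79} or from Peterson's recurrence~\cite[Exercise 11.11]{Kac90}, and there are closed forms at low level in some hyperbolic algebras~\cite{FF83,KMW88}. For large roots one mostly has inequalities. These come from vertex algebras~\cite{Fr85,Bo86}, from automorphic forms~\cite{Ni02,KL13}, from quiver varieties~\cite{Ti21}, and from the non-vanishing of brackets~\cite{Ma21}.

Kac and Peterson~\cite[Appendix 1]{KP84} proved that for a positive imaginary root $\beta$ of a symmetrizable algebra the limit $\psi(\beta)=\lim_n n^{-1}\log\mult(n\beta)$ exists, and that it is positive when $(\beta,\beta)<0$. By analogy with free Lie algebras, they conjectured the following. If the generalized Cartan matrix is indecomposable of size $r$, and the root $\beta$ is interior to the convex cone spanned by the positive imaginary roots, then there is a constant $C(\beta)>0$ such that
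\begin{equation}\label{eq:KP}
\mult(n\beta)\sim C(\beta)\cdot\frac{e^{n\psi(\beta)}}{n^{(r+1)/2}}\qquad(n\to\infty).
\end{equation}

The multiplicities are encoded by the logarithm of a signed sum over the Weyl group, so their growth depends on the zeros of that sum. The obstacle to~\eqref{eq:KP} is that the sum is infinite and has massive cancellation. The relevant zero could conceivably lie where the sum ceases to converge, or be a singular or flat point of the zero set, and this could change the power of $n$. Other zeros of the same modulus could make the constant oscillate.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|l|}
\hline
Sequence & Positive root $\beta$ & Behaviour & Source\\ \hline
$\mult(n\beta)$ & $(\beta,\beta)>0$ & zero for $n\geq2$ & classical\\
$\mult(n\beta)$ & $(\beta,\beta)=0$ & periodic & classical\\
$\mult(n\beta)$ & interior to the imaginary cone & $C\,n^{-(r+1)/2}e^{n\psi(\beta)}$ & Theorem~\ref{thm:main}\\
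$\mult(n\beta)$ & $(\beta,\beta)<0$ & $C\,n^{-(s+1)/2}e^{n\psi(\beta)}$ & Theorem~\ref{thm:boundary}\\
$\dim L(\Lambda)_{\Lambda-n\beta}$ & interior to the imaginary cone & $C\,n^{-(r-1)/2}e^{n\psi(\beta)}$ & Theorem~\ref{thm:weights}\\ \hline
\end{tabular}
\vspace{0.05in}
\caption{Multiplicities along a ray. Here $s$ is the size of the support of the lowest Weyl conjugate of $\beta$, and $L(\Lambda)$ is an integrable highest weight module of dimension greater than one.}
\label{tab:results}
\end{table}

\subsection{Our Contribution}
We prove the conjecture~\eqref{eq:KP}. More precisely, we show that $\psi$ is real analytic in the interior of the imaginary cone, and that
\begin{equation}\label{eq:lead}
\mult(\beta)\sim M(\beta):=\frac{e^{\psi(\beta)}}{(2\pi)^{(r-1)/2}\,\beta_r}\,
\sqrt{\det\left(-\frac{\partial^2\psi}{\partial\beta_i\,\partial\beta_j}\right)_{1\leq i,j<r}}
\end{equation}
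as $\beta=\sum_i\beta_i\alpha_i$ tends to infinity in any closed subcone of the interior. Table~\ref{tab:results} lists this and our other results. They apply in particular to $E_{10}$ and $E_{11}$, and need no assumption on the signature of the Cartan matrix. We know of no earlier proof of the conjecture.

The strategy is the one which Melczer and Wilson~\cite{MW15} used for walks in the quadrant. One turns a signed orbit sum into a diagonal, and then finds the minimal critical points required by the theory of Pemantle and Wilson~\cite{PW02,PW13}. In~\cite{MW15} the group is finite, the function is rational, and the critical points can be calculated. Here the group is infinite, and we replace calculation by two structural properties. First, the multiplicities are non-negative, which forces the lowest Taylor term at a minimal point to be a product of linear forms. Second, the orbit sum solves a Laplace equation, which forces these forms to be orthogonal. The geometry of the imaginary cone then allows only one form, so the point is smooth.

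Section~\ref{sec:OS} recalls the orbit sum and derives the diagonal expression. Section~\ref{sec:ACSV} gives three conditions on a point under which asymptotics can be extracted, and Section~\ref{sec:Asm} verifies them and proves the conjecture. Section~\ref{sec:Boundary} treats boundary roots and weight multiplicities, and Section~\ref{sec:Conc} lists some remaining questions.

%-------------------------------------------------
\section{The Orbit Sum for Kac--Moody Algebras}
\label{sec:OS}
%-------------------------------------------------

Except in Theorem~\ref{thm:boundary}, $A=(a_{ij})$ is an indecomposable symmetrizable $r\times r$ generalized Cartan matrix of indefinite type, possibly singular. Let $V$ be the real vector space whose basis is the set of simple roots $\alpha_1,\dots,\alpha_r$, and let $Q$ be the root lattice. Fix a symmetric bilinear form on $V$, integral on $Q$, with $(\alpha_i,\alpha_i)>0$ and $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$. The Weyl group $W$ acts faithfully on $V$ by isometries. It is generated by the reflections $s_i=s_{\alpha_i}$, where $s_\delta\beta=\beta-2(\beta,\delta)\delta/(\delta,\delta)$.

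We view $\beta=\sum\beta_i\alpha_i$ as the linear form $\beta(z)=\sum\beta_iz_i$ on $\C^r$, and let $W$ act on $\C^r$ by duality. With $\bone=(1,\dots,1)$, the \emph{height} of $\beta$ is $|\beta|=\beta(\bone)$. Inequalities between vectors are coordinatewise. Define the closed convex cones
\[ K=\{\beta\geq0:(\beta,\alpha_i)\leq0\text{ for all }i\},\qquad Z=\{\beta: w\beta\geq0\text{ for all }w\in W\},\]
and let $\Zo$ be the interior of $Z$. We use the following standard facts~\cite[Chapters 1--5]{Kac90}.
\begin{enumerate}\itemsep=0.2em
\item[(R1)] Multiplicities are $W$-invariant, $\mult\beta\leq r^{|\beta|}$ for positive roots, and $s_i$ permutes the positive roots other than $\alpha_i$. Real roots have multiplicity one and positive norm, and no two positive real roots are proportional.
\item[(R2)] The set $\mI$ of positive imaginary roots is the union of the $W$-orbits of the non-zero vectors in $K\cap Q$ whose support is connected in the Dynkin diagram. In particular $\mI\subset Z$, and $\mI$ is closed under positive integer multiples.
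\item[(R3)] An indecomposable generalized Cartan matrix $B$ has exactly one of three types. It is affine if $Bu=0$ for some $u>0$, indefinite if $Bu<0$ for some $u>0$, and finite if $0\neq Bu\geq0$ for some $u>0$. In each type such a vector $u$ exists and can be taken integral. In finite type the form is positive definite, the Weyl group is finite, and all roots are real.
\end{enumerate}
A set $J$ of indices has \emph{finite type} if all its components do. In that case $W_J=\langle s_j:j\in J\rangle$ is finite, and we write $u_J$ for the vector in the span of $\{\alpha_j\}_{j\in J}$ with $(u_J,\alpha_j)=1$ for $j\in J$. The average of $u_J$ over $W_J$ is zero.

The next lemma collects properties of the imaginary cone, for which see also~\cite[Chapter 5]{Kac90} and~\cite{Dy19}. It shows in particular that $\Zo$ is the interior of the cone spanned by $\mI$.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
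\item[(a)] $K\subset Z$, and every $\omega\in K$ with $\omega>0$ lies in $\Zo$. In particular $\Zo\neq\emptyset$.
\item[(b)] If $\omega\in\Zo$ then $|w\omega|\leq|\omega|$ for only finitely many $w\in W$, and a conjugate of $\omega$ of least height lies in $K$. Moreover, $\Zo\cap Q\subset\mI$.
\item[(c)] If $\beta,\gamma\in Z$ then $(\beta,\gamma)\leq0$. The inequality is strict if $\beta,\gamma\neq0$ and $\beta+\gamma\in\Zo$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The cone $K$ is spanned by its lattice points, and each of these is a sum of lattice points of $K$ with connected support. Hence $K\subset Z$ by (R2).

Let $0<\omega\in K$ and $J=\{i:(\omega,\alpha_i)=0\}$. As $A$ is not affine, $J$ is a proper subset, so each component $J'$ of $J$ has a neighbour outside $J'$. The restriction $\omega'$ of $\omega$ to $J'$ therefore satisfies $(\omega',\alpha_j)\geq0$ for all $j\in J'$, with at least one strict inequality. By (R3), $J$ has finite type. For small $\epsilon>0$ the vector $\omega-\epsilon u_J$ is interior to $K$, so its $W_J$-average $\omega$ lies in $\Zo$.

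(b) Choose $\epsilon>0$ with $\omega\pm\epsilon\alpha_i\in Z$ for all $i$. Then $w\omega\pm\epsilon w\alpha_i\geq0$, so the entries of the integer matrix $w$ are bounded by $|w\omega|/\epsilon$. This gives the finiteness. A conjugate whose height is lowered by no $s_i$ lies in $K$. It has full support, so the last claim follows from (R2).

(c) For $\beta\in\Zo$ we may assume $\beta\in K$, and then $(\beta,\gamma)\leq0$ because $\gamma\geq0$. The general case follows by continuity.

Now suppose that $\beta,\gamma\neq0$, that $\beta+\gamma\in\Zo$, and that $(\beta,\gamma)=0$. We may assume $\beta+\gamma\in K$. For every $i$,
\[ 0\geq(\beta,s_i\gamma)=-2(\beta,\alpha_i)(\gamma,\alpha_i)/(\alpha_i,\alpha_i).\]
The numbers $(\beta,\alpha_i)$ and $(\gamma,\alpha_i)$ thus have non-negative product and non-positive sum, so both are non-positive. From $(\beta,\gamma)=0$ we get $(\beta,\alpha_i)=0$ for all $i\in\supp\gamma$. An index outside $\supp\beta$ belongs to $\supp\gamma$, so it has no neighbour in $\supp\beta$. Since the diagram is connected, $\beta>0$, and by symmetry $\gamma>0$. But then $A\beta=0$, contradicting (R3).
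\end{proof}

Let $\rho$ be a Weyl vector, so that $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$. For a dominant integral weight $\Lambda$, the \emph{orbit sum} is
\[ O_\Lambda(z)=\sum_{w\in W}\sgn(w)\,e^{-(\Lambda+\rho-w(\Lambda+\rho))(z)},\qquad O:=O_0.\]
The vectors $\Lambda+\rho-w(\Lambda+\rho)$ are distinct non-negative elements of $Q$.

\begin{theorem}[{\cite[\S10.4]{Kac90}}]\label{thm:WK}
As formal power series in $e^{-z_1},\dots,e^{-z_r}$,
\[ O(z)=\prod_{\beta\text{ a positive root}}\left(1-e^{-\beta(z)}\right)^{\mult\beta},\qquad
\sum_{\beta}\dim L(\Lambda)_{\Lambda-\beta}\;e^{-\beta(z)}=\frac{O_\Lambda(z)}{O(z)}.\]
\end{theorem}

Thus $-\log O=\sum_\beta c_\beta e^{-\beta(z)}$, where $c_\beta=\sum_{k\geq1}k^{-1}\mult(\beta/k)$. On $\mI$ the numbers $c_\beta$ are $W$-invariant and at least $1$.

Put $\lambda(\beta)=2(\rho,\beta)-(\beta,\beta)$ and $\Box=\sum_{i,j}(\alpha_i,\alpha_j)\partial_i\partial_j$. Since $\lambda(\rho-w\rho)=0$ for all $w$, we have
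\begin{equation}\label{eq:Laplace}
\Box O+\sum_i(\alpha_i,\alpha_i)\,\partial_iO=0.
\end{equation}
Written in terms of $\log O$, this is Peterson's recurrence
\begin{equation}\label{eq:Peterson}
\lambda(\beta)\,c_\beta=-\sum_{\gamma+\gamma'=\beta}(\gamma,\gamma')\,c_\gamma c_{\gamma'}.
\end{equation}
On the cone $K$ this recurrence has no cancellation.

\begin{lemma}\label{lem:super}
\begin{enumerate}
\item[(a)] If $0\neq\beta\in K\cap Q$ then $\lambda(\beta)c_\beta\geq\sum|(\gamma,\gamma')|\,c_\gamma c_{\gamma'}$, where the sum is over ordered pairs $\gamma,\gamma'\in\mI$ with $\gamma+\gamma'=\beta$.
\item[(b)] There is a constant $C_0$ such that $c_\beta\leq C_0|\beta+\mu|^2c_{\beta+\mu}$ for all $\beta\in\mI$ and $\mu\in\Zo\cap Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c_\gamma\neq0$ then $\gamma$ lies in $\mI$ or is a multiple of a positive real root. In the second case $(\gamma,\beta-\gamma)=(\gamma,\beta)-(\gamma,\gamma)<0$ for $\beta\in K$. Together with Lemma~\ref{lem:cone}(c), this shows that every term on the right of~\eqref{eq:Peterson} contributes non-negatively, which proves (a).

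For (b), note that $\beta+\mu\in\Zo$, and apply (a) to a conjugate $w(\beta+\mu)$ of least height. Keep only the term $\gamma=w\beta$, $\gamma'=w\mu$. We have $c_\mu\geq1$, and $|(\beta,\mu)|\geq1$ by Lemma~\ref{lem:cone}(c). Finally $\lambda(w(\beta+\mu))\leq C_0|w(\beta+\mu)|^2\leq C_0|\beta+\mu|^2$ for a constant $C_0$ depending only on the form.
\end{proof}

\subsection{Diagonal expressions}
The real roots produce zeros of $O$ which play no role in the asymptotics, so we divide them out. Let $\Pi(z)=\prod_\delta(1-e^{-\delta(z)})$, where $\delta$ runs over the positive real roots. Let $\mU$ be the convex hull of $W\cdot\R^r_{>0}$. This set is open and $W$-invariant, and $\omega(x)>0$ for $x\in\mU$ and $0\neq\omega\in Z$. The convergence statement in the next lemma is classical~\cite[\S10.6]{Kac90}.

\begin{lemma}\label{lem:hol}
The series $O_\Lambda$ and the product $\Pi$ converge absolutely and locally uniformly on $\mU+i\R^r$, and $O_\Lambda/\Pi$ is holomorphic there.
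\end{lemma}

\begin{proof}
For each of the series $O_\Lambda$ and $\sum_\delta e^{-\delta(z)}$, the set of real points of absolute convergence is convex and contains $\R^r_{>0}$. It is also $W$-invariant. Indeed, $s_i$ permutes the terms of the first series up to sign and a common exponential factor, and it changes only one term of the second. So this set contains $\mU$.

The product $\Pi$ vanishes only on the distinct hyperplanes $\delta(z)=2\pi ik$ with $k\in\Z$, and it vanishes on each to first order. On such a hyperplane the terms of $O_\Lambda$ indexed by $w$ and $s_\delta w$ cancel, because their exponents differ by an integer multiple of $\delta$.
\end{proof}

Define
\[ H=O/\Pi,\qquad F(z)=\sum_{\beta\in\mI}c_\beta e^{-\beta(z)},\]
and let $\mD$ be the interior of $\{x\in\R^r:F(x)<\infty\}$. The set $\mD$ is convex and $W$-invariant. It contains all points with sufficiently large coordinates, and $\oD+\R^r_{>0}\subset\mD$. Theorem~\ref{thm:WK} and analytic continuation give the expression we need.

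\begin{theorem}\label{thm:diag}
On $(\mD\cap\mU)+i\R^r$ we have $H=e^{-F}$. Consequently $H$ is $W$-invariant, and on this tube it has no zeros and satisfies
\[ \frac{\partial_rH(z)}{H(z)}=\sum_{\beta\in\mI}\beta_r\,c_\beta\,e^{-\beta(z)}.\]
\end{theorem}

In the variables $e^{-z_1},\dots,e^{-z_r}$, the sequence $n\beta_rc_{n\beta}$ is therefore the diagonal in direction $\beta$ of the meromorphic function $\partial_rH/H$.

%-------------------------------------------------
\section{Analytic Combinatorics in Several Variables}
\label{sec:ACSV}
%-------------------------------------------------

We work in logarithmic coordinates, so the minimal points of~\cite{PW13} are the zeros of $H$ whose real part lies on $\partial\mD$. We shall often use Pringsheim's theorem in the following form: a series $\sum_nb_ne^{-nt}$ with $b_n\geq0$, which converges for $t>0$ and extends analytically to $t=0$, converges for some $t<0$.

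\begin{lemma}\label{lem:boundary}
Let $x\in\partial\mD\cap\mU$. Then $H(x)=0$. Let $P$ be the lowest non-zero homogeneous term in the Taylor series of $H$ at $x$. If $P$ has no zero on the segment from $\bone$ to $u\in\R^r$, then $x+tu\in\mD$ for all small $t>0$.
\end{lemma}

\begin{proof}
The series $F(x+t\bone)$ converges for $t>0$ and diverges for $t<0$. It equals $-\log H(x+t\bone)$ for small $t>0$, so $H(x)=0$ by Pringsheim's theorem. For small $t>0$, the segment from $x+t\bone$ to $x+tu$ lies in $\mU$ and contains no zero of $H$. It starts in $\mD$ and, by the first claim, does not meet $\partial\mD$.
\end{proof}

Since $c_{k\beta}\geq1$ for $\beta\in\mI$ and $k\geq1$, every $x\in\oD$ satisfies $\beta(x)\geq0$ for all $\beta\in\mI$, and hence for all $\beta\in Z$. For $\omega\in\Zo$ it follows that $\omega(x)\geq\epsilon\|x\|$ on $\oD$, with $\epsilon>0$ locally uniform in $\omega$. From now on we \emph{define}
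\[ \psi(\omega)=\min_{x\in\oD}\omega(x)\qquad(\omega\in\Zo).\]
Theorem~\ref{thm:main} will show that this is the growth rate of Kac and Peterson.

We call $x$ a \emph{contributing point} for $\omega$ if it attains this minimum, lies in $\mU$, and has the following properties.
\begin{enumerate}\itemsep=0.2em
\item[(C1)] \textbf{(smooth and critical)} $\nabla H(x)=\tau\cdot(\omega_1,\dots,\omega_r)$ for some $\tau>0$.
\item[(C2)] \textbf{(strictly minimal)} $H(x+i\theta)\neq0$ for all $\theta\in\R^r\setminus2\pi\Z^r$.
\item[(C3)] \textbf{(nondegenerate)} $\partial_v^2H(x)<0$ for all non-zero $v\in\R^r$ with $\omega(v)=0$.
\end{enumerate}
The following is a version of the smooth point theorem of Pemantle and Wilson~\cite{PW02}. We include their residue argument, adapted to our domain.

\begin{prop}\label{prop:smooth}
Suppose that every $\omega\in\Zo$ has a contributing point $x(\omega)$. Then $x(\omega)$ is the unique minimizer of $\omega$ on $\oD$, the functions $x(\omega)$ and $\psi(\omega)>0$ are real analytic, and the matrix in~\eqref{eq:lead} is positive definite.

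Let $G$ be holomorphic and $2\pi i\Z^r$-periodic on $\mU+i\R^r$, and write $G/H=\sum_{\beta\in Q}a_\beta e^{-\beta(z)}$ on $(\mD\cap\mU)+i\R^r$. Then there are continuous functions $g_k$ such that, for every $N\geq1$,
\[ a_\beta=\beta_r\,M(\beta)\left(\frac{G(x(\beta))}{\partial_rH(x(\beta))}+\sum_{k=1}^{N-1}\frac{g_k(\beta/|\beta|)}{|\beta|^k}+\mathcal{O}\left(|\beta|^{-N}\right)\right),\]
uniformly for $\beta/|\beta|$ in a compact subset of $\Zo$.
\end{prop}

\begin{proof}
If there were a second minimizer, the segment joining it to $x=x(\omega)$ would lie in $\partial\mD$. Then $H$ would vanish on this segment near $x$, contradicting (C3). Uniqueness and the bound $\omega(x)\geq\epsilon\|x\|$ make $x(\omega)$ continuous. By (C3) the system $H(x)=0$, $\nabla H(x)=\tau\omega$ has invertible Jacobian in $(x,\tau)$, so $x(\omega)$ is analytic. Hence $\psi(\omega)=\omega(x(\omega))$ is analytic, with $\nabla\psi=x(\omega)$. It is positive because $x(\omega)\in\mU$.

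Write $z=(z',z_r)$ and $x=x(\beta)$. Since $\partial_rH(x)>0$, the zero set of $H$ near $x$ is a graph $z_r=\phi(z')$. By (C3) the Hessian $\Phi$ of $\phi$ at $x'$ is positive definite, and by (C1) we have $\beta'+\beta_r\nabla\phi(x')=0$. Differentiating this equation in $\beta'$ shows that the matrix in~\eqref{eq:lead} equals $(\beta_r\Phi)^{-1}$.

By Lemma~\ref{lem:boundary}, the point $y=(x',x_r+\epsilon)$ lies in $\mD$ for all small $\epsilon>0$, and hence for all $\epsilon>0$. Thus, for small $\epsilon$,
\[ a_\beta=\frac1{(2\pi)^r}\int_{[-\pi,\pi]^r}\frac{G(y+i\theta)}{H(y+i\theta)}\,e^{\beta(y+i\theta)}\,d\theta.\]
Put $z'=x'+i\theta'$. By (C1) and (C2) we can choose $\epsilon$, then $\eta>0$, and then $\epsilon'>0$ so that the following hold.
\begin{itemize}
\item For $\|\theta'\|\leq\eta$, the only zero of $H(z',\cdot)$ modulo $2\pi i$ with $|\Re z_r-x_r|\leq\epsilon$ is the simple zero $\phi(z')$, and $|\phi(z')-x_r|<\epsilon/2$.
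\item For the other $\theta'$, there is no zero with $-\epsilon'\leq\Re z_r-x_r\leq\epsilon$.
\end{itemize}
By continuity and compactness these choices can be made locally uniformly in $\beta/|\beta|$. Move the $z_r$ contour to real part $x_r-\epsilon$ in the first case and $x_r-\epsilon'$ in the second. For some $\epsilon''>0$ this gives
\[ a_\beta=\frac1{(2\pi)^{r-1}}\int_{\|\theta'\|\leq\eta}\frac{G}{\partial_rH}\big(z',\phi(z')\big)\,e^{\beta'(z')+\beta_r\phi(z')}\,d\theta'+\mathcal{O}\left(e^{\psi(\beta)-\epsilon''|\beta|}\right).\]
The exponent is $\psi(\beta)-\frac12\beta_r\,\theta'^{T}\Phi\theta'+\mathcal{O}(|\beta|\,\|\theta'\|^3)$. For small $\eta$ its real part has a unique maximum, at the nondegenerate critical point $\theta'=0$. Laplace's method~\cite[Theorem 7.7.5]{Ho83} now gives a uniform expansion in powers of $|\beta|^{-1}$, with prefactor
\[ e^{\psi(\beta)}(2\pi)^{-(r-1)/2}\det(\beta_r\Phi)^{-1/2}=\beta_rM(\beta).\qedhere\]
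\end{proof}

%-------------------------------------------------
\section{Asymptotics}
\label{sec:Asm}
%-------------------------------------------------

It remains to find a contributing point for each $\omega\in\Zo$. The group $W$ preserves $\mD$, $\mU$, $H$ and $\Z^r$. By Lemma~\ref{lem:cone}(b) we may therefore fix $\omega\in\Zo\cap K$.

\subsection{The Location of the Minimal Point}
We first show that the minimum is attained where the orbit sum converges.

\begin{lemma}\label{lem:away}
If $x\in\oD$ and $\xi\in\mI\cap K$, then $\xi(x)>0$.
\end{lemma}

\begin{proof}
Fix $\mu\in\Zo\cap K\cap Q$ and let $\mu_N=\mu+N\xi$, which lies in the same set for $N\geq0$. Put $a=|(\mu,\xi)|$ and $b=|(\xi,\xi)|$, so that $a>0$ by Lemma~\ref{lem:cone}(c). Lemma~\ref{lem:super}(a), applied to the decompositions $\mu_N=k\xi+\mu_{N-k}$, gives
\[ \lambda(\mu_N)\,c_{\mu_N}\geq\sum_{k=1}^Nk\big(a+(N-k)b\big)=a\,\frac{N(N+1)}2+b\,\frac{N^3-N}6.\]
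Since $\lambda(\mu_N)=\mathcal{O}(N+bN^2)$, we obtain $c_{\mu_N}\to\infty$.

For $\beta\in\Zo\cap K\cap Q$, the same lemma applied to $2\beta=\beta+\beta$ gives
\[ 4\big((\rho,\beta)+|(\beta,\beta)|\big)\,c_{2\beta}\geq|(\beta,\beta)|\,c_\beta^2.\]
As $|(\mu_N,\mu_N)|\geq|(\mu,\mu)|+2aN$, the ratio $(\rho,\beta)/|(\beta,\beta)|$ is bounded over all $\beta=2^j\mu_N$ with $j,N\geq0$. So there is $\kappa>0$ with $c_{2\beta}\geq\kappa c_\beta^2$ for all these $\beta$, and therefore
\[ \kappa\, c_{2^j\mu_N}\geq(\kappa\, c_{\mu_N})^{2^j}.\]
For $y\in\mD$ the terms of $F(y)$ are bounded, and letting $j\to\infty$ gives $\kappa c_{\mu_N}\leq e^{\mu_N(y)}$. This inequality extends to $y=x$ by continuity. Hence $\mu(x)+N\xi(x)\to\infty$.
\end{proof}

\begin{prop}\label{prop:location}
The minimum of $\omega$ on $\oD$ is attained at a point $x\geq0$ such that $J=\{i:x_i=0\}$ has finite type. This point lies in $\partial\mD\cap\mU$.
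\end{prop}

\begin{proof}
The stabilizer of $\omega$ is finite by Lemma~\ref{lem:cone}(b), and averaging over it gives a minimizer $x$ which it fixes. If $(\omega,\alpha_i)=0$ then $s_ix=x$, so $x_i=0$. If $(\omega,\alpha_i)<0$ then $\omega(s_ix)\geq\omega(x)$ gives $x_i\geq0$.

If a component of $J$ were not of finite type, it would support some $\xi\in\mI\cap K$ by (R2) and (R3). Then $\xi(x)=0$, contradicting Lemma~\ref{lem:away}. So $J$ has finite type. For small $\epsilon>0$ the point with coordinates $x_i+\epsilon(u_J,\alpha_i)$ lies in $\R^r_{>0}$, and its $W_J$-average is $x$. Thus $x\in\mU$. Finally, a non-zero linear form has no minimum at an interior point, so $x\in\partial\mD$.
\end{proof}

We keep this point $x$ and this set $J$ in the next two subsections.

\subsection{The Smoothness of the Minimal Point}
Let $P$ be the lowest homogeneous Taylor term of $H$ at $x$, and let $m\geq1$ be its degree. We first factor $P$, using the non-negativity of the $c_\beta$.\footnote{The study of a minimal point through this polynomial follows Baryshnikov and Pemantle~\cite{BP11}. Polynomials whose negative powers are Laplace transforms of positive measures are studied by Scott and Sokal~\cite{SS14}.}

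\begin{lemma}\label{lem:split}
We have $P(z)=P(\bone)\,\ell_1(z)\cdots\ell_m(z)$, where $P(\bone)>0$ and the $\ell_j$ are vectors of height one in $Z$, not necessarily distinct.
\end{lemma}

\begin{proof}
As $t\downarrow0$, the functions $t^{-m}H(x+tz)$ converge locally uniformly to $P(z)$. They have no zeros with $\Re z>0$, and they are positive at $\bone$. By Hurwitz's theorem the same holds for $P$.

Write $\partial=\partial_1+\dots+\partial_r$. Let $\nu_t$ be the measure on $Z$ with mass $t|\beta|c_\beta e^{-\beta(x)}$ at $t\beta$, for each $\beta\in\mI$. For $u\in\R^r_{>0}$, Theorem~\ref{thm:diag} gives
\[ \int_Ze^{-\gamma(u)}\,d\nu_t(\gamma)=t\,\frac{\partial H}{H}(x+tu)\longrightarrow\frac{\partial P(u)}{P(u)}.\]
Apply the continuity theorem for Laplace transforms to the finite measures $e^{-|\gamma|}d\nu_t(\gamma)$. It shows that $\partial P/P$ is the Laplace transform on $\R^r_{>0}$ of a positive measure $\nu$ on $Z$.

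Since $\partial P/P$ is homogeneous of degree $-1$, uniqueness of Laplace transforms gives $\nu(sE)=s\,\nu(E)$ for all $s>0$ and Borel sets $E$. So $\nu$ has no atom at the origin. In the coordinates $\gamma=s\ell$ with $|\ell|=1$, it has the form $ds\,d\sigma(\ell)$ for a finite measure $\sigma$ on the compact set $\{\ell\in Z:|\ell|=1\}$. Integrating over $s$ gives $\partial P(u)/P(u)=\int d\sigma(\ell)/\ell(u)$.

Fix $v\in\R^r$ and factor $P(v+s\bone)=P(\bone)\prod_{j=1}^m(s+\zeta_j)$. For large $s$ we obtain
\[ \sum_{j=1}^m\frac1{s+\zeta_j}=\int\frac{d\sigma(\ell)}{s+\ell(v)}.\]
By analytic continuation and Stieltjes inversion, the $\zeta_j$ are real, and the image of $\sigma$ under $\ell\mapsto\ell(v)$ is the sum of unit masses at $\zeta_1,\dots,\zeta_m$. Taking $v$ to be each coordinate vector shows that $\sigma$ has finite support. Taking $v$ to separate the points of this support shows that $\sigma$ is a sum of $m$ unit masses, say at $\ell_1,\dots,\ell_m$. For every $v$ the $\zeta_j$ are then the numbers $\ell_j(v)$, and setting $s=0$ gives the factorization.
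\end{proof}

\begin{prop}\label{prop:simple}
We have $m=1$ and $\ell_1=\omega/|\omega|$. Thus $x$ satisfies {\rm(C1)}.
\end{prop}

\begin{proof}
Let $\Delta_J$ be the finite set of positive roots supported on $J$, which are exactly the positive roots vanishing at $x$. Put $p=\prod_{\delta\in\Delta_J}\delta$. The lowest Taylor term of $O=\Pi H$ at $x$ is a non-zero multiple of $pP$, so the terms of lowest degree in~\eqref{eq:Laplace} give $\Box(pP)=0$. Also $\Box p=0$: this polynomial is anti-invariant under $W_J$, hence divisible by $p$, and it has smaller degree. Expanding $\Box(pP)/(pP)$ and evaluating at $\bone$, we find
\begin{equation}\label{eq:harm}
\sum_{j\neq k}(\ell_j,\ell_k)+2\sum_{\delta\in\Delta_J}\frac{S_\delta}{|\delta|}=0,\qquad\text{where }S_\delta=\sum_{j=1}^m\frac{(\delta,\ell_j)}{|\ell_j|}.
\end{equation}

For $\delta\in\Delta_J$ the reflection $s_\delta$ fixes $x$ and $H$. It therefore fixes $P$ and permutes the $\ell_j$ up to scalars. The expression for $S_\delta$ is unchanged by rescaling the $\ell_j$, so it is unchanged when each $\ell_j$ is replaced by $s_\delta\ell_j$. Averaging the two expressions gives
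\[ S_\delta=\frac12\sum_j(\delta,\ell_j)\left(\frac1{|\ell_j|}-\frac1{|s_\delta\ell_j|}\right)=-\sum_j\frac{(\delta,\ell_j)^2\,|\delta|}{(\delta,\delta)\,|\ell_j|\,|s_\delta\ell_j|}\leq0,\]
because $s_\delta\ell_j\in Z\setminus\{0\}$ has positive height. By Lemma~\ref{lem:cone}(c) the other terms of~\eqref{eq:harm} are also non-positive. Hence
\begin{equation}\label{eq:orth}
(\ell_j,\ell_k)=0\qquad(j\neq k).
\end{equation}

Suppose that $u\in\R^r$ satisfies $\ell_j(u)>0$ for all $j$. By Lemmas~\ref{lem:boundary} and~\ref{lem:split}, $x+tu\in\mD$ for small $t>0$, so $\omega(u)\geq0$ by minimality. Replacing $u$ by $u+\epsilon\bone$ extends this to the case where all $\ell_j(u)\geq0$. By Farkas' lemma, $\omega$ is a non-negative combination of the $\ell_j$. Thus $\ell_1+\dots+\ell_m\in\epsilon\omega+Z\subset\Zo$ for small $\epsilon>0$.

If $m\geq2$, Lemma~\ref{lem:cone}(c) now gives $(\ell_1,\ell_2+\dots+\ell_m)<0$, contradicting~\eqref{eq:orth}. So $m=1$, and $\omega$ is a positive multiple of $\ell_1$.
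\end{proof}

\subsection{Strict Minimality and Nondegeneracy}
Both remaining conditions follow from one consequence of Lemma~\ref{lem:super}(b).

\begin{lemma}\label{lem:rigid}
Let $g:Q\to\R_{\geq0}$ have polynomial growth. Suppose that there are $\mu\in\Zo\cap Q$ and $\eta>0$ with $\max\{g(\beta),g(\beta+\mu)\}\geq\eta$ for all $\beta\in Q$. Then the function
\[ F_g(t)=\sum_{\beta\in\mI}g(\beta)\,c_\beta\,e^{-\beta(x+t\bone)}\qquad(t>0)\]
does not extend analytically to $t=0$.
\end{lemma}

\begin{proof}
Otherwise the series converges at $t=-2\epsilon$ for some $\epsilon>0$. For $\beta\in\mI$ we have $\beta+\mu\in\mI$, and Lemma~\ref{lem:super}(b) gives
\[ \eta\,c_\beta\leq g(\beta)\,c_\beta+C_0|\beta+\mu|^2g(\beta+\mu)\,c_{\beta+\mu}.\]
Multiplying by $e^{-\beta(x-\epsilon\bone)}$ and summing shows that $F(x-\epsilon\bone)<\infty$. This contradicts $x\in\partial\mD$.
\end{proof}

\begin{prop}\label{prop:strict}
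The point $x$ satisfies {\rm(C2)} and {\rm(C3)}.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:simple}, $H(x+t\bone)$ has a simple zero at $t=0$. Note also that the lattice points of the open cone $\Zo$ generate the group $Q$.

Let $\theta\in\R^r\setminus2\pi\Z^r$, and choose $\mu\in\Zo\cap Q$ with $e^{i\mu(\theta)}\neq1$. Lemma~\ref{lem:rigid} applies to $g(\beta)=2-2\cos\beta(\theta)$, for which
\[ e^{F_g(t)}=\frac{H(x+t\bone+i\theta)\,H(x+t\bone-i\theta)}{H(x+t\bone)^2}.\]
Suppose that $H(x+i\theta)=0$. Then its complex conjugate $H(x-i\theta)$ also vanishes, and the quotient is holomorphic at $t=0$. The quotient is at least $1$ for $t>0$, so its logarithm is holomorphic at $t=0$ too. This contradiction proves (C2).

Let $v\neq0$ satisfy $\omega(v)=0$, and choose $\mu\in\Zo\cap Q$ with $\mu(v)\neq0$. Lemma~\ref{lem:rigid} applies to $g(\beta)=\beta(v)^2$, for which
\[ F_g(t)=\left(\frac{\partial_vH}{H}\right)^2(x+t\bone)-\frac{\partial_v^2H}{H}(x+t\bone).\]
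The first term is holomorphic at $t=0$ because $\partial_vH(x)=0$. The second term therefore has a pole, so $\partial_v^2H(x)\neq0$. Since $F_g(t)\geq0$ and $H(x+t\bone)>0$ for small $t>0$, this derivative is negative. This proves (C3).
\end{proof}

\subsection{The Kac--Peterson Conjecture}

\begin{theorem}\label{thm:main}
Let $A$ be an indecomposable symmetrizable $r\times r$ generalized Cartan matrix of indefinite type. Then $\psi$ is positive and real analytic on $\Zo$, and the quantity $M(\beta)$ in~\eqref{eq:lead} is positive. There are continuous functions $g_k$ such that, for every $N\geq1$,
\[ \mult(\beta)=M(\beta)\left(1+\sum_{k=1}^{N-1}\frac{g_k(\beta/|\beta|)}{|\beta|^k}+\mathcal{O}\left(|\beta|^{-N}\right)\right),\]
uniformly for positive roots $\beta$ with $\beta/|\beta|$ in a compact subset of $\Zo$. In particular, \eqref{eq:KP} holds for every $\beta\in\Zo\cap Q$, with $C(\beta)=e^{-\psi(\beta)}M(\beta)$.
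\end{theorem}

\begin{proof}
By Propositions~\ref{prop:location}, \ref{prop:simple} and~\ref{prop:strict}, every $\omega\in\Zo$ has a contributing point. Theorem~\ref{thm:diag} and Proposition~\ref{prop:smooth}, with $G=\partial_rH$, give the stated expansion for $c_\beta$.

In particular $c_\beta=\mathcal{O}(e^{\psi(\beta)})$ on the cone in question. As $\psi$ is homogeneous of degree one,
\[ 0\leq c_\beta-\mult(\beta)\leq\sum_{k\geq2,\ \beta/k\in Q}c_{\beta/k}=\mathcal{O}\left(|\beta|\,e^{\psi(\beta)/2}\right),\]
which is exponentially smaller than $M(\beta)$. Homogeneity also gives $M(n\beta)=C(\beta)\,n^{-(r+1)/2}e^{n\psi(\beta)}$.
\end{proof}

The product $\Pi$ is positive on $\R^r_{>0}$. By Lemma~\ref{lem:boundary}, the set $\mD\cap\R^r_{>0}$ is therefore the connected component of $\{x>0:O(x)\neq0\}$ containing the points with large coordinates. When $x(\beta)>0$, both $\psi(\beta)$ and $C(\beta)$ can thus be computed from the orbit sum alone.

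\begin{example}
Let $A=\left(\begin{smallmatrix}2&-3\\-3&2\end{smallmatrix}\right)$ and $\beta=\alpha_1+\alpha_2$. With $y_i=e^{-z_i}$,
\[ O=1-y_1-y_2+y_1y_2^4+y_1^4y_2-y_1^4y_2^{12}-y_1^{12}y_2^4+\cdots.\]
By symmetry and uniqueness, the contributing point has $y_1=y_2=y$, where $y\approx0.550475$ is the smallest positive zero of $1-2y+2y^5-2y^{16}+2y^{45}-\cdots$. Hence
\[ \mult(n\beta)\sim C\cdot\frac{y^{-2n}}{n^{3/2}},\qquad C^2=\frac{y-5y^5+16y^{16}-\cdots}{4\pi\,(y-9y^5+64y^{16}-\cdots)}.\]
Numerically, $y^{-2}\approx3.3001$ and $C\approx0.487$.
\end{example}

%-------------------------------------------------
\section{Boundary Roots and Weight Multiplicities}
\label{sec:Boundary}
%-------------------------------------------------

A root of negative norm on the boundary of the imaginary cone is conjugate to an interior root of a smaller algebra. This gives the asymptotics along every remaining ray of roots of negative norm.

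\begin{theorem}\label{thm:boundary}
Let $A$ be any symmetrizable generalized Cartan matrix, and let $\beta$ be a positive root with $(\beta,\beta)<0$. Let $s$ be the size of the support of the conjugate of $\beta$ in $K$. Then $\mult(n\beta)\sim C\,n^{-(s+1)/2}e^{n\psi}$ for some constants $C,\psi>0$.
\end{theorem}

\begin{proof}
By (R1) and (R2) we may assume that $\beta\in K$ and that its support $J$ is connected. The submatrix $A_J$ has indefinite type, since the form is positive semi-definite in the other two types. Roots supported on $J$ have the same multiplicity for $A$ and for $A_J$. By Lemma~\ref{lem:cone}(a), $\beta$ is interior to the imaginary cone of $A_J$, so Theorem~\ref{thm:main} applies.
\end{proof}

Passing from roots to weights changes only the numerator of the diagonal expression, so the contributing point stays the same. To see that the new numerator does not vanish there, we use a theorem of Kac and Peterson~\cite{KP84}, \cite[Proposition 11.10]{Kac90}. Let $A$ be indecomposable and symmetrizable, and let $\Lambda$ be dominant integral with $(\Lambda,\alpha_i)\neq0$ for some $i$. The theorem states that the character of $L(\Lambda)$ has the same open region of absolute convergence as the series $\sum_\beta\mult(\beta)e^{-\beta(z)}$ over the positive roots.

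\begin{theorem}\label{thm:weights}
Let $A$ be as in Theorem~\ref{thm:main}, and let $\Lambda$ be dominant integral with $(\Lambda,\alpha_i)\neq0$ for some $i$. There is a positive real analytic function $E_\Lambda$ such that
\[ \dim L(\Lambda)_{\Lambda-\beta}\sim E_\Lambda(\beta/|\beta|)\cdot|\beta|\cdot\mult(\beta)\qquad(|\beta|\to\infty),\]
uniformly for $\beta/|\beta|$ in a compact subset of $\Zo$.
\end{theorem}

\begin{proof}
Let $G=O_\Lambda/\Pi$, which is holomorphic by Lemma~\ref{lem:hol}. By Theorem~\ref{thm:WK}, the weight multiplicities are the coefficients of $G/H$. In view of Proposition~\ref{prop:smooth} and Theorem~\ref{thm:main}, it suffices to show that $G(x)\neq0$ for each $x=x(\omega)$. We can then take $E_\Lambda(\omega)=\omega_rG(x)/\partial_rH(x)$.

Suppose that $G(x)=0$. Then $(G/H)(x+t\bone)$ is holomorphic at $t=0$. By Pringsheim's theorem the character converges near $y=x-\epsilon\bone$ for some $\epsilon>0$, so $\sum_\beta\mult(\beta)e^{-\beta(y)}<\infty$. Since $\mI$ is closed under multiples, $\beta(y)>0$ for all $\beta\in\mI$. Hence $F(y)=-\sum_{\beta\in\mI}\mult(\beta)\log(1-e^{-\beta(y)})$ is finite, contradicting $x\in\partial\mD$.
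\end{proof}

%-------------------------------------------------
\section{Conclusion}
\label{sec:Conc}
%-------------------------------------------------

The exponent $(r+1)/2$ predicted by Kac and Peterson has a geometric explanation: a smooth, strictly curved hypersurface in $r$ variables accounts for $(r-1)/2$, and the logarithm adds $1$. Several questions remain. Our estimates are not uniform as the direction approaches the boundary of the imaginary cone, and it would be interesting to describe the transition near an isotropic ray. The proof uses the invariant form throughout, so it does not cover non-symmetrizable matrices. Finally, the growth rate $\psi$ is now described by the zeros of an explicit series. Locating those zeros for a given hyperbolic algebra would show how far the upper bounds of~\cite{Fr85,Ni02,KL13} are from the true multiplicities.

\end{document}
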